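\documentclass[11pt]{scrartcl}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{braket}

\newtheorem{vor}{Assumption}[section]
\newtheorem{theorem}[vor]{Theorem}
\newtheorem{lem}[vor]{Lemma}
\newtheorem{cor}[vor]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\NN}{\mathfrak{N}}
\newcommand{\WW}{\mathfrak{W}}
\newcommand{\dd}{\mathrm{d}}

\begin{document}
\title{The Polaron at Positive Temperature: Return to Equilibrium and Absence of Ballistic Motion at All Couplings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\textsc{Abstract}. We consider an electron in $\R^3$ coupled to phonons at positive temperature, and prove that it thermalizes. From every normal initial state, the momentum of the electron and the phonon field around it converge to thermal equilibrium. The electron leaves every bounded region, but its asymptotic velocity and its Drude weight are zero. The coupling constant and the temperature are arbitrary, and Fr\"ohlich's interaction is treated without cut-offs. We assume that one phonon branch has a superlinear dispersion relation at large wavenumbers. For exactly dispersionless phonons, return to equilibrium is false.
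\end{abstract}

\section{Introduction and Main Results}
\label{Section: Introduction}

The Fr\"ohlich polaron \cite{F37} describes an electron interacting with the phonons of a polar crystal. At zero temperature the dressed electron behaves like a free particle. Brooks and Seiringer \cite{BS} proved, in combination with the upper bound of \cite{MMS}, that at large coupling $\alpha$ its energy-momentum relation below the continuum threshold is close to the parabola $|P|^2/(2\alpha^4m)$ predicted by Landau and Pekar \cite{LP}. Brooks \cite{B} completed the proof of the corresponding formula for the effective mass. A wave packet built on this dispersion curve keeps its velocity forever. The theory of polaron transport rests on a second statement, namely that at any positive temperature collisions with thermal phonons erase the memory of the initial velocity, see e.g.\ \cite{FHIP}. The purpose of this paper is to prove this loss of memory at fixed and arbitrary values of the coupling and the temperature.

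We allow for $J\geq 1$ phonon branches, with dispersion relations $\varepsilon=(\varepsilon_j)$ and form factors $v=(v_j)$. With $p:=-i\nabla_x$ and $f_x(k):=e^{-ik\cdot x}f(k)$, the Hamiltonian is formally
\begin{align*}
\mathbb{H}=p^2+\dd\Gamma(\varepsilon)+a(v_x)+a^\dagger(v_x)
\end{align*}
on $L^2(\R^3)\otimes\mathcal{F}$, where $\mathcal{F}$ is the Fock space over $L^2(\R^3,\mathbb{C}^J)$. Up to a change of units, the model of \cite{BS} is the case $J=1$, $\varepsilon=1$ and $v(k)=-\sqrt{\alpha}\,(\sqrt{2}\pi|k|)^{-1}$. We fix an inverse temperature $0<\beta<\infty$ and put $\rho:=(e^{\beta\varepsilon}-1)^{-1}$ and $\|f\|_\beta:=\|\sqrt{1+2\rho}\,f\|$.

\begin{vor}
\label{Assumption}
The functions $\varepsilon_j>0$ and $v_j$ are measurable, real-valued and radial, and the following holds.
\begin{itemize}
\item[(i)] $\|(1+|k|)^{-1}v\|_\beta<\infty$.
\item[(ii)] There are $R,c>0$ and $1<s\leq2$, with $(s,c)\neq(2,1)$, such that on $\{|k|>R\}$ the function $v_1$ is continuous and has no zeros, $\varepsilon_1$ is smooth, and $\partial^\gamma(\varepsilon_1(k)-c|k|^s)=o(|k|^{s-|\gamma|})$ as $|k|\to\infty$ for all multi-indices $\gamma$.
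\end{itemize}
\end{vor}

Condition (ii) concerns a single branch at arbitrarily large wavenumbers. The following examples are covered, for all $\alpha>0$ and $0<c\neq1$.
\begin{itemize}
\item Fr\"ohlich's form factor with $\varepsilon(k)=1+c|k|^2$, or with $\varepsilon(k)=1+c(|k|-R)_+^2$. The latter model differs from the one in \cite{BS} only for $|k|>R$.
\item The unmodified Fr\"ohlich model, together with an arbitrarily weak coupling to one further branch that satisfies (i) and (ii).
\item An impurity in a Bose condensate, with $\varepsilon(k)=|k|\sqrt{1+c^2|k|^2}$ and $v=\sqrt{\alpha}\,|k|\varepsilon^{-1/2}e^{-|k|^2}$.
\end{itemize}

The field at positive temperature is described in the Araki--Woods representation \cite{AW} on $\mathcal{F}\otimes\mathcal{F}$, with vacuum $\Omega$. For $\|f\|_\beta<\infty$ let
\begin{align*}
\phi(f):=(a+a^\dagger)\big(\sqrt{1+\rho}\,f\big)\otimes1+1\otimes(a+a^\dagger)\big(\sqrt{\rho}\,\bar f\big),\qquad W(f):=e^{i\phi(f)},
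\end{align*}
and let $\mathfrak{R}$ be the von Neumann algebra generated by the $W(f)$. The observables of the coupled system form the algebra $\mathfrak{M}:=\mathcal{B}(L^2(\R^3))\otimes\mathfrak{R}$ on $\mathcal{H}:=L^2(\R^3)\otimes\mathcal{F}\otimes\mathcal{F}$. Unit vectors in $\mathcal{H}$ describe states in which the electron is arbitrary and the field deviates locally from equilibrium. With $v^\Lambda:=\chi(|k|\leq\Lambda)v$ we define
\begin{align*}
\K_0:=p^2+\dd\Gamma(\varepsilon)\otimes1-1\otimes\dd\Gamma(\varepsilon),\qquad\K_\Lambda:=\K_0+\phi(v^\Lambda_x).
\end{align*}
We show in Section \ref{Section: Construction} that $\K_\Lambda$ converges in the strong resolvent sense to a self-adjoint operator $\K$ as $\Lambda\to\infty$. It generates the time evolution $\tau_t(A):=e^{it\K}Ae^{-it\K}$ belonging to $\mathbb{H}$, and we write $\Psi_t:=e^{-it\K}\Psi$.

An unconfined electron has no equilibrium position. We therefore consider the von Neumann algebra $\NN\subset\mathfrak{M}$ generated by the operators $e^{iz\cdot p}$ and $W(f_x)$, i.e., by the momentum of the electron and the field as seen from the electron. Section \ref{Section: Construction} also provides a faithful normal state $\omega_\beta$ on $\NN$ that satisfies the KMS condition for $\tau_t$ at inverse temperature $\beta$. It is the Gibbs state of the interacting system. Our main result says that every state converges to it.

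\begin{theorem}
\label{Theorem: Main}
Let Assumption \ref{Assumption} hold. Then for all unit vectors $\Psi\in\mathcal{H}$, all $A\in\NN$ and all $q\neq0$,
\begin{align}
\label{Equation-Main}
\lim_{t\to\pm\infty}\braket{\Psi_t|A|\Psi_t}=\omega_\beta(A),\qquad\lim_{t\to\pm\infty}\braket{\Psi_t|Ae^{iq\cdot x}|\Psi_t}=0.
\end{align}
\end{theorem}

In particular, the momentum distribution of the electron converges to a limit that is independent of the initial state, and $\omega_\beta$ is the only invariant normal state on $\NN$. Theorem \ref{Theorem: Main} also determines the qualitative motion of the polaron, which is neither trapped nor ballistic.

\begin{cor}
\label{Corollary: Transport}
Let Assumption \ref{Assumption} hold. Then for all $\Psi\in\mathcal{H}$ and $r,\delta>0$,
\begin{align}
\label{Equation-Transport}
\lim_{t\to\infty}\big\|\chi(|x|\leq r)\Psi_t\big\|=0,\qquad\lim_{t\to\infty}\big\|\chi(|x|\geq\delta t)\Psi_t\big\|=0.
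\end{align}
Moreover $\omega_\beta(p^2)<\infty$, and $\omega_\beta(p\cdot\tau_t(p))\to0$ as $t\to\infty$.
\end{cor}

The Drude weight is $\frac{4\beta}{3}$ times the time average of $\omega_\beta(p\cdot\tau_t(p))$. For a free particle of mass $M$ it equals $1/M$, so it is the natural positive temperature counterpart of the inverse effective mass. By Corollary \ref{Corollary: Transport} it vanishes, however low the temperature and however weak or strong the coupling.

Some dispersion is necessary for Theorem \ref{Theorem: Main}. If $\varepsilon=1$, then $e^{2\pi i\K_0}=e^{2\pi ip^2}$, and Theorem \ref{Theorem: Construction} below, which uses only condition (i), shows that $e^{2\pi i\K}\in\NN$. Either this conserved quantity is not a scalar or the dynamics is periodic, and in both cases Eq.~(\ref{Equation-Main}) fails. Whether the Drude weight vanishes for $\varepsilon=1$ remains open. We also do not treat linearly growing dispersion relations or the resonant case $(s,c)=(2,1)$. Finally, our proof gives no rate of convergence, so it does not show that the motion is diffusive or that the mobility is finite.

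Return to equilibrium has mostly been studied for confined systems at weak coupling \cite{JP1,BFS,FM}. Results at arbitrary coupling exist for classical confined systems \cite{JP2,EPR}. For a moving electron, Erd\H{o}s \cite{E} derived the linear Boltzmann equation in a weak coupling limit. De Roeck and Fr\"ohlich \cite{DF} and De Roeck and Kupiainen \cite{DK} controlled all times, and even proved diffusion, for a heavy and weakly coupled lattice particle with internal states. We are not aware of an earlier proof of Eq.~(\ref{Equation-Main}) for a particle in the continuum, even at weak coupling, or of one for a translation invariant particle-field model without a small parameter.

\medskip

\textbf{Proof strategy of Theorem \ref{Theorem: Main}.} We use a non-commutative version of Hopf's argument, in the form in which Babillot \cite{Ba} and Coud\`ene \cite{C} applied it to the mixing of hyperbolic flows. The roles of the stable and unstable foliations are played by the outgoing and incoming Weyl operators $W_\pm(f)$. These exist by Cook's method, as in \cite{HK}, because free phonons disperse uniformly in the position of the electron. Every weak limit of $\tau_t(A)$ as $t\to\pm\infty$ commutes with the $W_\pm(f)$ of the same sign. Since $\omega_\beta$ is faithful, one can take a limit into the future and a limit into the past in either order. This produces an observable that commutes with both families. It is here that the temperature has to be positive.

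It remains to show that such an observable is trivial. As in \cite{EPR}, this is a problem of controllability. The product $W_+(f)W_-(f)^*$ is the scattering operator of the fully interacting system for a classical phonon wave. We choose this wave to be intense, of short wavelength, and so fast that the polaron has no time to move, in the spirit of the high velocity method of \cite{EW}. Its ponderomotive potential then acts on the electron as an instantaneous kick $F(x)$. Kicks at nearby times generate all observables of the electron, and translation invariance takes care of the field.

The generator $\K$ is not bounded from below, so conservation of energy is of no use in these steps. We replace it by conservation of relative entropy, combined with the commutator method of Lieb and Yamazaki \cite{LY}. This also removes the ultraviolet cut-off.

\medskip

\textbf{Outline.} In Section \ref{Section: Construction} we construct $\K$ and $\omega_\beta$ and derive the a priori bounds. Section \ref{Section: Asymptotic Fields} introduces the asymptotic fields and contains the controllability result, Theorem \ref{Theorem: Control}. In Section \ref{Section: Proof} we prove Theorem \ref{Theorem: Main} and Corollary \ref{Corollary: Transport}. Appendix \ref{Appendix} states the facts on relative entropy that we use, as well as an estimate on free wave packets.

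\section{Construction of the Dynamics and the Gibbs State}
\label{Section: Construction}

This section uses only part (i) of Assumption \ref{Assumption}. We start from the non-interacting system. Let $\psi_\beta\in L^2(\R^3)$ be the normalized Gaussian with $\widehat{\psi_\beta}(p)\propto e^{-\beta p^2/2}$, and let $\omega_0$ be the state on $\NN$ given by $\Omega_0:=\psi_\beta\otimes\Omega$. For a normal state $\psi$ on $\NN$ we write $S(\psi):=S(\psi|\omega_0)$ for the relative entropy. For a unit vector $\Psi\in\mathcal{H}$, $S(\Psi)$ is the relative entropy of the corresponding state. Note that conjugation with $e^{it\K_0}$, or with $e^{iq\cdot x}$, maps $\NN$ onto itself.

\begin{lem}
\label{Lemma: Free State}
The state $\omega_0$ is faithful and $\beta$-KMS for the dynamics generated by $\K_0$. If $\Psi=\psi\otimes\Omega$ with $|\widehat\psi(p)|=\widehat{\psi_\beta}(p-q)$, then $S(\Psi)=\beta|q|^2$.
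\end{lem}
\begin{proof}
The algebra $\NN$ is the crossed product of $\mathfrak{R}$ by the translations, in its defining representation. The vacuum state on $\mathfrak{R}$ is faithful, translation invariant and $\beta$-KMS for the free field evolution. The modular group of its dual weight therefore acts on $W(f_x)$ by the free field evolution and fixes $e^{iz\cdot p}$, see \cite[Section X.1]{T}. Since
\begin{align*}
\braket{\psi\otimes\Omega|W(f_x)e^{iz\cdot p}|\psi\otimes\Omega}=\braket{\Omega|W(f)|\Omega}\int|\widehat\psi(p)|^2e^{iz\cdot p}\,\dd p,
\end{align*}
the state of $\psi\otimes\Omega$ is obtained from the dual weight by inserting a density proportional to $|\widehat\psi(p)|^2$, which lies in the centralizer. For $\psi=\psi_\beta$ this multiplies the modular group by conjugation with $e^{-it\beta p^2}$, see \cite[Section VIII.2]{T}, and the first claim follows. The state of $\Psi$ has the density $e^{\beta(2q\cdot p-|q|^2)}$ with respect to $\omega_0$, which gives the second.
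\end{proof}

Thus $\Omega_0$ is separating for $\NN$, and every normal state on $\NN$ is given by a vector in $\mathcal{H}$. We denote by $\mathcal{D}$ the linear span of the unit vectors with finite relative entropy. It is dense, since it contains $e^{iq\cdot x}\psi_\beta\otimes U\Omega$ for all $q$ and all unitaries $U\in\mathfrak{R}'$.

The operator $\K_\Lambda$ is essentially self-adjoint on the vectors in the domain of $\K_0$ with finitely many quanta. Indeed, $\K_0$ preserves the number $n$ of quanta, and $\phi(v_x^\Lambda)$ changes it by one and has norm $O(\sqrt{n+1})$. The components of a vector in a deficiency space therefore satisfy $\sum_{l\leq n}\|\Psi^{(l)}\|^2\leq C\sqrt{n+1}\,\|\Psi^{(n)}\|\|\Psi^{(n+1)}\|$, which forces $\Psi=0$.

Given a sequence $\Lambda_n\to\infty$, we put
\begin{align*}
X_n:=\phi(v_x^{\Lambda_n}),\qquad Q_n:=\max\{-M_n,\min\{X_n,M_n\}\}\in\NN.
\end{align*}
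For fixed $n$, the operator $\K_0+Q_n$ converges to $\K_{\Lambda_n}$ on a core as $M_n\to\infty$. Furthermore $X_n$ is a centered Gaussian variable in the state $\omega_0$. We can hence choose the $M_n$ so large that the difference of the resolvents of $\K_0+Q_n$ and $\K_{\Lambda_n}$ tends to zero strongly, and that
\begin{align}
\label{Equation-Truncation}
\omega_0\big(e^{n|X_n-Q_n|}\big)\leq2.
\end{align}
The following Lemma bounds the interaction in terms of the relative entropy.

\begin{lem}
\label{Lemma: Entropy}
There are constants $C$ and $\delta_m\to0$ such that for all unit vectors $\Phi$ with $S(\Phi)<\infty$ and all $n\geq m$,
\begin{gather}
\label{Equation-Moments}
\|p\Phi\|^2\leq C(1+S(\Phi)),\qquad\|\phi(g_x)\Phi\|^2\leq C\|g\|_\beta^2(1+S(\Phi)),\\
\label{Equation-FormBound}
|\braket{\Phi|Q_n-Q_m|\Phi}|\leq\delta_m(1+S(\Phi)).
\end{gather}
If $\Psi$ is as in Lemma \ref{Lemma: Free State}, then also
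\begin{align}
\label{Equation-Bilinear}
|\braket{\Phi|Q_n-Q_m|\Psi}|\leq\delta_m\big(1+|q|+S(\Phi)^{1/2}\big).
\end{align}
\end{lem}
\begin{proof}
Eq.~(\ref{Equation-Moments}) follows from Lemma \ref{Lemma: Facts}(a), applied to $\beta p^2/2$ and to $\phi(g_x)^2/(4\|g\|_\beta^2)$, since $p$ and $\phi(g_x)$ are Gaussian in the state $\omega_0$. In the same way, Eq.~(\ref{Equation-Truncation}) gives $|\braket{\Phi|X_n-Q_n|\Phi}|\leq(1+S(\Phi))/n$.

Put $g_j:=ik_j|k|^{-2}(v^{\Lambda_n}-v^{\Lambda_m})$ for $j=1,2,3$. By Assumption \ref{Assumption}(i), $\|g_j\|_\beta\to0$ as $m\to\infty$, uniformly in $n\geq m$. For $\Phi,\Psi$ of finite relative entropy, Eq.~(\ref{Equation-Moments}) allows us to differentiate the identity
\begin{align*}
\braket{e^{-iz\cdot p}\Phi|\phi((g_j)_x)|e^{-iz\cdot p}\Psi}=\braket{\Phi|\phi((g_j)_{x+z})|\Psi}
\end{align*}
with respect to $z_j$ at $z=0$. Summing over $j$, we obtain for every $q\in\R^3$
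\begin{align*}
\braket{\Phi|X_n-X_m|\Psi}=i\sum_{j=1}^3\Big(\braket{(p_j-q_j)\Phi|\phi((g_j)_x)\Psi}-\braket{\phi((g_j)_x)\Phi|(p_j-q_j)\Psi}\Big).
\end{align*}
For $\Psi=\Phi$ and $q=0$, this and Eq.~(\ref{Equation-Moments}) prove Eq.~(\ref{Equation-FormBound}). For $\Psi$ as in Lemma \ref{Lemma: Free State} we have $\|(p-q)\Psi\|=C$ and $\|\phi(g_x)\Psi\|=\|g\|_\beta$. By Eq.~(\ref{Equation-Truncation}) we also have $\|(X_n-Q_n)\Psi\|^2=\omega_0((X_n-Q_n)^2)\leq2n^{-2}$. This proves Eq.~(\ref{Equation-Bilinear}).
\end{proof}

Let $\omega_n$ be the KMS state for $\K_0+Q_n$ from Lemma \ref{Lemma: Facts}(b). We are going to obtain the dynamics from the limit of these states.

\begin{theorem}
\label{Theorem: Construction}
The operators $\K_\Lambda$ and $\K_0+Q_n$ converge in the strong resolvent sense to a self-adjoint operator $\K$, and $u_t:=e^{it\K}e^{-it\K_0}\in\NN$. The states $\omega_n$ converge in norm to a faithful normal state $\omega_\beta$ with $S(\omega_\beta)<\infty$, which is $\beta$-KMS for $\tau_t$. Moreover, uniformly in $n$ and $t$,
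\begin{align}
\label{Equation-EntropyConservation}
S\big(e^{-it(\K_0+Q_n)}\Psi\big)\leq C(1+S(\Psi)).
\end{align}
\end{theorem}
\begin{proof}
Since each $Q_m$ is bounded, Eq.~(\ref{Equation-FormBound}) with a large fixed $m$ gives
\begin{align}
\label{Equation-RelativeBound}
\beta|\psi(Q_n)|\leq\tfrac12S(\psi)+C
\end{align}
for all normal states $\psi$, uniformly in $n$. By Lemma \ref{Lemma: Facts}(b) there are numbers $\ell_n$ with
\begin{align}
\label{Equation-FreeEnergy}
S(\psi|\omega_n)=S(\psi)+\beta\psi(Q_n)+\ell_n.
\end{align}
The left side is conserved by the dynamics of $\K_0+Q_n$, so Eq.~(\ref{Equation-EntropyConservation}) follows from Eq.~(\ref{Equation-RelativeBound}).

As $\omega_0(Q_n)=0$, the choice $\psi=\omega_0$ shows that $\ell_n=S(\omega_0|\omega_n)\geq0$. The choice $\psi=\omega_n$ shows that $S(\omega_n)+\ell_n=-\beta\omega_n(Q_n)$, which is finite. By Eq.~(\ref{Equation-RelativeBound}), both $S(\omega_n)$ and $\ell_n$ are therefore bounded. Next, the choice $\psi=\omega_m$ yields
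\begin{align*}
0\leq S(\omega_m|\omega_n)=\beta\omega_m(Q_n-Q_m)+\ell_n-\ell_m.
\end{align*}
The first term on the right tends to zero as $n,m\to\infty$, by Eq.~(\ref{Equation-FormBound}). Exchanging $n$ and $m$, we see that $\ell_n$ converges and that $S(\omega_m|\omega_n)\to0$. By Lemma \ref{Lemma: Facts}(a), $\omega_n$ converges in norm to a normal state $\omega_\beta$ for which $S(\omega_\beta|\omega_0)$ and $S(\omega_0|\omega_\beta)$ are finite. In particular $\omega_\beta$ is faithful.

By Lemma \ref{Lemma: Facts}(b) and (c), the unitaries $e^{it(\K_0+Q_n)}e^{-it\K_0}$ converge strongly to some $u_t\in\NN$. Up to a phase and a rescaling of $t$, this is the Connes cocycle of $\omega_\beta$ with respect to $\omega_0$. Hence $u_te^{it\K_0}$ is a strongly continuous unitary group $e^{it\K}$, and it implements the rescaled modular group of $\omega_\beta$, which is the KMS condition. By the choice of $M_n$, also $\K_{\Lambda_n}$ converges to $\K$. Interlacing two sequences shows that the limits do not depend on the sequence $\Lambda_n$.
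\end{proof}

We record two consequences for the motion of the electron. The first one identifies $2p$ as its velocity.

\begin{lem}
\label{Lemma: Velocity}
Let $\Psi\in\mathcal{D}$. Then $\sup_t\|p\Psi_t\|<\infty$. If $G(x,t)$ is smooth with bounded derivatives, then $t\mapsto e^{it\K}G\Psi_t$ is absolutely continuous, with derivative
\begin{align*}
e^{it\K}\big(\partial_tG-i\Delta G+2\nabla G\cdot p\big)\Psi_t.
\end{align*}
\end{lem}
\begin{proof}
Let $\Psi^n_t:=e^{-it(\K_0+Q_n)}\Psi$. By Eqs.~(\ref{Equation-Moments}) and (\ref{Equation-EntropyConservation}), $\|p\Psi^n_t\|$ is bounded uniformly in $n$ and $t$. Hence $p\Psi_t^n$ converges weakly to $p\Psi_t$, which obeys the same bound. The operator $G(1+\delta p^2)^{-1}$ has a bounded commutator with $\K_0$. Its commutator with $Q_n$ is bounded and tends to zero strongly as $\delta\to0$, since $Q_n$ commutes with $G$. Letting $\delta\to0$, we obtain the integrated form of the claim with $\K_0+Q_n$ in place of $\K$. We test it against a fixed vector and let $n\to\infty$.
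\end{proof}

The second one says that a very fast electron does not feel the interaction for a short time. Let
\begin{align}
\label{Equation-Displacement}
y_t^q:=e^{-iq\cdot x}\tau_t(e^{iq\cdot x})=\big(e^{-iq\cdot x}u_te^{iq\cdot x}\big)e^{it(2q\cdot p+|q|^2)}u_t^*\in\NN.
\end{align}

\begin{lem}
\label{Lemma: Short Time}
Let $z\in\R^3$ and $q:=z/(2t)$. Then $e^{-it|q|^2}y_t^q\to e^{iz\cdot p}$ strongly as $t\downarrow0$.
\end{lem}
\begin{proof}
We have to show that the unitaries $e^{-iq\cdot x}u_te^{iq\cdot x}\in\NN$ tend to $1$ strongly. As $\Omega_0$ is separating, it suffices that $\braket{\Psi|u_t|\Psi}\to1$ for $\Psi:=e^{iq\cdot x}\Omega_0$. By Duhamel's formula,
\begin{align*}
|\braket{\Psi|u_t-1|\Psi}|\leq\limsup_{n\to\infty}\int_0^t\big|\braket{e^{-it'(\K_0+Q_n)}\Psi|Q_n|e^{-it'\K_0}\Psi}\big|\,\dd t'.
\end{align*}
The vector on the right is as in Lemma \ref{Lemma: Free State}. The one on the left has relative entropy at most $C(1+|q|^2)$, by Eq.~(\ref{Equation-EntropyConservation}). Using Eq.~(\ref{Equation-Bilinear}), the integral is thus at most $t\|Q_m\|+C\delta_m(t+|z|)$. We let $t\to0$ and then $m\to\infty$.
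\end{proof}

\section{Asymptotic Fields and Controllability}
\label{Section: Asymptotic Fields}

From now on we use Assumption \ref{Assumption}(ii). After increasing $R$, we can assume that the Hessian of $\varepsilon_1$ is positive definite for $|k|>R$. We call $f$ \emph{admissible} if it belongs to the first branch, vanishes for $|k|\leq R$, and $v_1f\in C_c^\infty(\{|k|>R\})$. For such $f$ we put $f^t:=e^{-it\varepsilon}f$ and
\begin{align*}
V_f(x,t):=2\,\mathfrak{Im}\int v_1(k)f(k)e^{ik\cdot x-it\varepsilon_1(k)}\,\dd k.
\end{align*}
This is the potential that the classical wave $f^t$ exerts on the electron. By stationary phase, $\sup_x|V_f(x,t)|\leq C_f(1+|t|)^{-3/2}$. For any such potential $V$, let $U_V(t,t_0)$ be the unitary solution of
\begin{align*}
i\partial_tU_V(t,t_0)=\tau_t(V(x,t))U_V(t,t_0),\qquad U_V(t_0,t_0)=1.
\end{align*}
Its Dyson series converges in norm for all $t,t_0\in[-\infty,\infty]$, and we write $U_V:=U_V(\infty,-\infty)$. Finally, let $\mathfrak{A}$ be the $*$-algebra generated by all $e^{iz\cdot p}$, $e^{iq\cdot x}$ and $W(g_x)$.

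\begin{lem}
\label{Lemma: Asymptotic Fields}
For admissible $f$, the norm limits $W_\pm(f):=\lim_{t\to\pm\infty}\tau_t(W(f^t))$ exist and satisfy
\begin{align}
\label{Equation-Scattering}
W_+(f)=U_{V_f}W_-(f),\qquad\tau_t(W_\pm(f))=W_\pm(f^{-t}).
\end{align}
For every $A\in\mathfrak{A}$ we have $\|[\tau_t(A),W_\pm(f)]\|\to0$ as $t\to\pm\infty$.
\end{lem}
\begin{proof}
Let $\Lambda$ be so large that $f$ is supported in $\{|k|\leq\Lambda\}$, and let $X:=\phi(v_x^\Lambda)$. The commutation relations give $W(f^t)XW(f^t)^*=X+V_f(x,t)$. Let $F_M$ denote truncation at $\pm M$, and $\tau'$ the dynamics of $\K_0+F_M(X)$. Since $e^{it\K_0}W(f^t)e^{-it\K_0}=W(f)$, we have
\begin{align*}
i\partial_t\,\tau_t'(W(f^t))=\tau'_t\big(F_M(X+V_f)-F_M(X)\big)\,\tau_t'(W(f^t)).
\end{align*}
The difference in parentheses is bounded by $\sup_x|V_f|$ and converges strongly to $V_f$ as $M\to\infty$. Letting $M\to\infty$ and then $\Lambda\to\infty$ in the integrated equation, we find $\tau_t(W(f^t))=U_{V_f}(t,0)W(f)$. This proves the existence of the limits and Eq.~(\ref{Equation-Scattering}).

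For the last claim it suffices to show that $\|[A,W(f^t)]\|\to0$ for the generators of $\mathfrak{A}$. Only $A=W(g_x)$ gives a non-zero commutator, and its norm is at most $2\sup_x|\braket{g_x|f^t}|$. This tends to zero by stationary phase, after approximating $\bar g_1f$ in $L^1$ by functions in $C_c^\infty(\{|k|>R\})$.
\end{proof}

Let $\WW$ be the von Neumann algebra generated by all $W_+(f)$ and $W_-(f)$ with admissible $f$. By Eq.~(\ref{Equation-Scattering}) it is invariant under $\tau_t$ and contains the operators $U_{V_f}$. The following is our main technical result.

\begin{theorem}
\label{Theorem: Control}
The algebra $\WW$ contains $\mathcal{B}(L^2(\R^3))\otimes1$.
\end{theorem}

\subsection{Fast Wave Packets}

Fix $0\neq\widehat\mu\in C_c^\infty(\R^3)$ and let $\mu(x):=\int\widehat\mu(q)e^{iq\cdot x}\dd q$. For large $\lambda$ and $1\leq|\nu|\leq2$ we put
\begin{gather*}
\kappa:=\lambda\nu,\qquad w:=\lambda^{s-1},\qquad\theta:=\kappa\cdot x-t\varepsilon_1(\kappa),\\
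h(x,t):=\int\widehat\mu(q)e^{iq\cdot x-it(\varepsilon_1(\kappa+q)-\varepsilon_1(\kappa))}\,\dd q.
\end{gather*}
Thus $he^{i\theta}$ is a free phonon wave whose group velocity is of order $w$. Note that $w\to\infty$ and $w\leq\lambda$. We write $\E$ for the uniform average over $\nu$. According to Lemma \ref{Lemma: Packet} there is a function $b(x,t)\in[0,1]$, depending on $\kappa$, such that
\begin{align}
\label{Equation-Envelope}
|h|+|\nabla h|+|\Delta h|+w^{-1}|\partial_th|\leq Cb,\qquad\sup_x\E\,b(x,t)^2\leq C(1+w|t|)^{-3}.
\end{align}
The average over $\nu$ is what makes the second bound independent of the position of the electron. We consider the potential
\begin{align*}
V:=\lambda\sqrt{w}\,\big(he^{i\theta}+\bar he^{-i\theta}\big),
\end{align*}
which equals $V_f$ for $v_1f=i\lambda\sqrt w\,\widehat\mu(\cdot-\kappa)$. Hence $U_{\epsilon V}\in\WW$ for all $\epsilon>0$. The response of the electron to this wave is described by
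\begin{align*}
g:=\lambda\sqrt{w}\,\big(a_+he^{i\theta}+a_-\bar he^{-i\theta}\big),\qquad a_\pm:=\big(\pm\varepsilon_1(\kappa)-|\kappa|^2\big)^{-1}.
\end{align*}
Since $(s,c)\neq(2,1)$, we have $|a_\pm|\leq C\lambda^{-2}$. Moreover
\begin{align}
\label{Equation-Ponderomotive}
\lambda^2(a_++a_-)\longrightarrow\frac{\gamma}{|\nu|^2},
\end{align}
where $\gamma=-2$ for $s<2$ and $\gamma=2/(c^2-1)$ for $s=2$. We have $(i\partial_t+\Delta)e^{\pm i\theta}=a_\pm^{-1}e^{\pm i\theta}$, so Eq.~(\ref{Equation-Envelope}) gives
\begin{align}
\label{Equation-Corrector}
|g|\leq C\lambda^{-1/2}b,\qquad|(i\partial_t+\Delta)g-V|+|\nabla g|\leq C\sqrt w\,b,\qquad|Vg|\leq Cwb^2.
\end{align}
Let $r:=(i\partial_t+\Delta)g-V+2i\nabla g\cdot p$. For $\Psi\in\mathcal{D}$ and $L\geq0$, Lemma \ref{Lemma: Velocity}, Eqs.~(\ref{Equation-Envelope}) and (\ref{Equation-Corrector}) and the Cauchy--Schwarz inequality yield
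\begin{align}
\label{Equation-Remainder}
\E\int_\R\|r\Psi_t\|\,\dd t&\leq C_\Psi\sqrt w\int_\R(1+w|t|)^{-3/2}\,\dd t\leq C_\Psi w^{-1/2},\\
\label{Equation-Tail}
\E\int_{|t|\geq L/w}\|Vg\Psi_t\|\,\dd t&\leq C(1+L)^{-1/2}\|\Psi\|.
\end{align}

The next Lemma identifies the effect of the wave. With $\zeta(\nu):=cs|\nu|^{s-2}\nu$, let
\begin{align*}
F_L(x):=\gamma\,\E\,|\nu|^{-2}\int_{-L}^L|\mu(x-\sigma\zeta(\nu))|^2\,\dd\sigma,\qquad F:=\lim_{L\to\infty}F_L.
\end{align*}
A change of variables gives $\E|\mu(x-\sigma\zeta(\nu))|^2\leq C|\sigma|^{-3}$, and hence $\|F-F_L\|_\infty\leq CL^{-2}$. Thus $F$ is a real, continuous, non-zero function that vanishes at infinity.

\begin{lem}
\label{Lemma: Kick}
The multiplication operator $F(x)$ belongs to $\WW$.
\end{lem}
\begin{proof}
Let $0<\epsilon<1$, and abbreviate $U(t,t_0):=U_{\epsilon V}(t,t_0)$. For $\Psi\in\mathcal{D}$ put $\Xi(t):=e^{it\K}(1+\epsilon g)\Psi_t$. Then $\|\Xi(t)-\Psi\|\leq C\lambda^{-1/2}\|\Psi\|$, and $\Xi(\pm\infty)=\Psi$. By Lemma \ref{Lemma: Velocity}, $\Xi'(t)=-i\epsilon e^{it\K}(V+r)\Psi_t$. Differentiating $U(t_1,t)\Xi(t)$, the terms $\epsilon V$ cancel and we obtain
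\begin{align}
\label{Equation-Duhamel}
\Xi(t_1)-U(t_1,t_0)\Xi(t_0)=i\int_{t_0}^{t_1}U(t_1,t)e^{it\K}\big(\epsilon^2Vg-\epsilon r\big)\Psi_t\,\dd t.
\end{align}
We first take $t_0=\infty$. By Eq.~(\ref{Equation-Remainder}) and Eq.~(\ref{Equation-Tail}) with $L=0$, every $\Phi\in\mathcal{D}$ satisfies
\begin{align}
\label{Equation-AlmostIdentity}
\limsup_{\lambda\to\infty}\E\sup_t\|(U(t,\infty)-1)\Phi\|\leq C\epsilon^2\|\Phi\|.
\end{align}
Next we take $t_0=-\infty$ and $t_1=\infty$. For unit vectors $\Phi,\Psi\in\mathcal{D}$ this gives, as $\lambda\to\infty$,
\begin{align*}
\E\braket{\Phi|U_{\epsilon V}-1|\Psi}=-i\epsilon^2\,\E\int_\R\braket{U(t,\infty)\Phi|e^{it\K}Vg\Psi_t}\dd t+o(1).
\end{align*}
Let $L\geq1$. The part of the integral with $|t|\geq L/w$ is at most $CL^{-1/2}$ on average, by Eq.~(\ref{Equation-Tail}). On the remaining interval $\int\sup_x|Vg|\,\dd t\leq CL$. By Eq.~(\ref{Equation-AlmostIdentity}), replacing $U(t,\infty)\Phi$ by $\Phi$ there costs at most $C\epsilon^2L+o(1)$. After substituting $t=\sigma/w$, we are left with
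\begin{align*}
\E\int_{-L}^L\Big\langle\Phi_{\sigma/w}\Big|\lambda^2\Big((a_++a_-)|h|^2+a_+h^2e^{2i\theta}+a_-\bar h^2e^{-2i\theta}\Big)\Big|\Psi_{\sigma/w}\Big\rangle\,\dd\sigma.
\end{align*}
As $\lambda\to\infty$ we have $\Phi_{\sigma/w}\to\Phi$ and $\Psi_{\sigma/w}\to\Psi$, while $h(x,\sigma/w)\to\mu(x-\sigma\zeta(\nu))$ uniformly in $x$. The terms containing $e^{\pm2i\theta}$ vanish in the limit by the Riemann--Lebesgue lemma. By Eq.~(\ref{Equation-Ponderomotive}) and dominated convergence, the expression thus converges to $\braket{\Phi|F_L|\Psi}$.

Let $Y_\epsilon\in\WW$ be a weak limit point of the contractions $\E\,U_{\epsilon V}$ as $\lambda\to\infty$. The constants $C$ above do not depend on $\Phi$ and $\Psi$, and $\mathcal{D}$ is dense. We have therefore shown that
\begin{align*}
\big\|Y_\epsilon-1+i\epsilon^2F\big\|\leq C\epsilon^2\big(\epsilon^2L+L^{-1/2}\big).
\end{align*}
The choice $L=\epsilon^{-4/3}$ shows that $i\epsilon^{-2}(Y_\epsilon-1)\to F$ in norm as $\epsilon\to0$.
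\end{proof}

\subsection{Proof of Theorem \ref{Theorem: Control}}

Translating $\mu$ in Lemma \ref{Lemma: Kick}, we see that $\WW$ contains all translates of $F$. These separate the points of $\R^3$, since a non-zero function vanishing at infinity has no period. By the Stone--Weierstrass theorem $\WW$ contains every continuous function of $x$ that vanishes at infinity, and hence every $e^{iq\cdot x}$. As $\WW$ is invariant under $\tau_t$, it contains the operators $y_t^q$ of Eq.~(\ref{Equation-Displacement}). By Lemma \ref{Lemma: Short Time} it contains every $e^{iz\cdot p}$. The operators $e^{iq\cdot x}$ and $e^{iz\cdot p}$ generate $\mathcal{B}(L^2(\R^3))$, which concludes the proof. \qed

\section{Proof of Theorem \ref{Theorem: Main}}
\label{Section: Proof}

We prove both limits in Eq.~(\ref{Equation-Main}) at once, by adding one periodic function of $x$ to the algebra. Fix $q\neq0$, and let $\NN_q$ be the von Neumann algebra generated by $\NN$ and $e^{iq\cdot x}$. It is invariant under $\tau_t$ by Eq.~(\ref{Equation-Displacement}). The joint translations
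\begin{align*}
T_z:=e^{-iz\cdot(p+P_f)},\qquad P_f:=\dd\Gamma(k)\otimes1-1\otimes\dd\Gamma(k),
\end{align*}
commute with $\NN$ and $\K_0$, and hence with $\K$. With $z_0:=2\pi q/|q|^2$, the operator $T_{z_0}$ commutes with $\NN_q$. The average $\int_0^1T_{\sigma z_0}AT_{\sigma z_0}^*\,\dd\sigma$ maps a finite sum $\sum_lA_le^{ilq\cdot x}$ with $A_l\in\NN$ to $A_0$. Such sums are weakly dense in $\NN_q$, so the average is a faithful normal conditional expectation of $\NN_q$ onto $\NN$. Composing it with $\omega_\beta$, we obtain a faithful normal $\tau_t$-invariant state $\omega$ on $\NN_q$. Theorem \ref{Theorem: Main} follows once we show that
\begin{align}
\label{Equation-Mixing}
\tau_t(A)\longrightarrow\omega(A)\quad\text{weakly as }t\to\pm\infty,\text{ for all }A\in\NN_q.
\end{align}

\begin{lem}
\label{Lemma: Commutant}
If $B\in\NN_q$ commutes with $\WW$, then $B$ is a scalar.
\end{lem}
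\begin{proof}
Since $B\in\mathfrak{M}$, Theorem \ref{Theorem: Control} gives $B=1\otimes B_0$ with $B_0\in\mathfrak{R}$. As $B$ commutes with $T_{z_0}$, the vector $B_0\Omega$ is invariant under $e^{-iz_0\cdot P_f}$. The operator $z_0\cdot P_f$ has absolutely continuous spectrum on the orthogonal complement of $\Omega$, so $B_0\Omega$ is a multiple of $\Omega$. The claim follows because $\Omega$ is separating for $\mathfrak{R}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Theorem: Main}]
Consider the GNS representation of $(\NN_q,\omega)$, with cyclic and separating vector $\xi$ and unitary group $\mathcal{U}_tA\xi:=\tau_t(A)\xi$. Its Hilbert space is separable. Let $t_n\to\infty$ be any sequence along which $\mathcal{U}_{t_n}$ converges weakly, say to $Z$. Then $\mathcal{U}_{-t_n}\to Z^*$, and $ZZ^*=Z^*Z$ since the $\mathcal{U}_t$ commute.

For $A\in\NN_q$, every weak limit point $B$ of the bounded sequence $\tau_{t_n}(A)$ satisfies $B\xi=ZA\xi$. As $\xi$ is separating, the sequence converges. The same applies to $\tau_{-t_n}(A)$, so we obtain linear contractions $\mathcal{T}_\pm$ on $\NN_q$ with
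\begin{align*}
\mathcal{T}_\pm(A):=\operatorname*{w-lim}_{n\to\infty}\tau_{\pm t_n}(A),\qquad\mathcal{T}_+(A)\xi=ZA\xi,\qquad\mathcal{T}_-(A)\xi=Z^*A\xi.
\end{align*}

We claim that $\mathcal{T}_\pm(A)$ commutes with all $W_\pm(f)$ of the same sign. For $A\in\mathfrak{A}\cap\NN_q$ this is Lemma \ref{Lemma: Asymptotic Fields}. By Kaplansky's density theorem, a general $A\in\NN_q$ is the strong limit of a bounded net $A_i\in\mathfrak{A}\cap\NN_q$. Then $\mathcal{T}_\pm(A_i)\xi\to\mathcal{T}_\pm(A)\xi$. The net $\mathcal{T}_\pm(A_i)$ is bounded and $\xi$ is separating, so $\mathcal{T}_\pm(A_i)\to\mathcal{T}_\pm(A)$ strongly. This proves the claim, and it also applies to $A^*$.

Since $Z$ is normal,
\begin{align*}
B:=\mathcal{T}_+(\mathcal{T}_-(A))=\mathcal{T}_-(\mathcal{T}_+(A)).
\end{align*}
Consequently $B$ and $B^*$ commute with both families $W_+(f)$ and $W_-(f)$. By Lemma \ref{Lemma: Commutant}, $B$ is a scalar, namely $\omega(B)=\omega(A)$. This means that $Z^*Z=\ket{\xi}\bra{\xi}$. Together with $Z\xi=\xi$ we get $Z=\ket{\xi}\bra{\xi}$, that is, $\mathcal{T}_\pm(A)=\omega(A)$. Every sequence tending to infinity has a subsequence of the type considered, so Eq.~(\ref{Equation-Mixing}) follows.
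\end{proof}

\begin{proof}[Proof of Corollary \ref{Corollary: Transport}]
By Eq.~(\ref{Equation-Main}), $\braket{\Psi_t|e^{iq\cdot x}|\Psi_t}\to0$ for all $q\neq0$. Integrating over $q$ against a Gaussian gives the first limit in Eq.~(\ref{Equation-Transport}).

Let $\Omega_\beta\in\mathcal{D}$ be a vector representing $\omega_\beta$. Eq.~(\ref{Equation-Moments}) shows that $\omega_\beta(p^2)<\infty$. The state $\omega_\beta$ is invariant under reflections, so $\omega_\beta(A)=0$ for every bounded odd function $A$ of $p$. For such $A$, Eq.~(\ref{Equation-Mixing}) gives $\omega_\beta(A\tau_t(A))\to0$. Approximating $p_j\Omega_\beta$ by vectors $A\Omega_\beta$, and using the invariance of $\omega_\beta$, we obtain $\omega_\beta(p_j\tau_t(p_j))\to0$. In particular
\begin{align*}
d(T):=\frac1T\sum_{j=1}^3\Big\|\int_0^T\tau_t(p_j)\Omega_\beta\,\dd t\Big\|\longrightarrow0\qquad\text{as }T\to\infty.
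\end{align*}

It remains to prove the second limit in Eq.~(\ref{Equation-Transport}). The unitaries $y_t^q$ satisfy $y_{t+T}^q=y_t^q\,\tau_t(y_T^q)$. As $\omega_\beta$ is invariant, the function $t\mapsto\|(y_t^q-1)\Omega_\beta\|$ is therefore subadditive. By Lemma \ref{Lemma: Velocity},
\begin{align*}
(y_T^q-1)\Omega_\beta=ie^{-iq\cdot x}\int_0^Te^{it\K}e^{iq\cdot x}\big(2q\cdot p+|q|^2\big)e^{-it\K}\Omega_\beta\,\dd t.
\end{align*}
The norm of this vector is at most $CT(|q|+|q|^2)$. For fixed $T$ and $q\to0$ it is at most $2|q|Td(T)+o(|q|)$, by dominated convergence. Dividing $[0,t]$ into intervals of length $T$ and one shorter interval, we conclude that for fixed $\eta\in\R^3$
\begin{align*}
\limsup_{t\to\infty}\big\|(y_t^{\eta/t}-1)\Omega_\beta\big\|\leq2|\eta|\,d(T).
\end{align*}
We let $T\to\infty$. Since $\Omega_\beta$ is separating for $\NN$, it follows that $y_t^{\eta/t}\to1$ strongly, and hence $\tau_t(e^{i\eta\cdot x/t})\to1$ strongly. The characteristic function of $x/t$ in the state $\Psi_t$ thus tends to $1$, and L\'evy's continuity theorem concludes the proof.
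\end{proof}

\appendix

\section{Auxiliary Results}
\label{Appendix}

We use the convention for Araki's relative entropy in which $S(\psi|\psi')=\mathrm{Tr}\,\varrho(\ln\varrho-\ln\varrho')$ for states given by density matrices $\varrho$ and $\varrho'$. All states in the following Lemma are normal states on a von Neumann algebra $\NN$.

\begin{lem}
\label{Lemma: Facts}
\begin{itemize}
\item[(a)] The relative entropy is invariant under automorphisms, jointly lower semicontinuous, and satisfies $\|\psi-\psi'\|^2\leq2S(\psi|\psi')$. If $\psi$ is faithful and $S(\psi|\psi')<\infty$, then $\psi'$ is faithful. For every self-adjoint $X\geq0$ affiliated with $\NN$,
\begin{align*}
\psi(X)\leq S(\psi|\psi')+\ln\psi'(e^X).
\end{align*}
\item[(b)] Let $\omega_0$ be a faithful $\beta$-KMS state for the dynamics generated by $\K_0$, and let $Q=Q^*\in\NN$. Then there are a faithful $\beta$-KMS state $\omega_Q$ for $\K_0+Q$ and a number $\ell\in\R$ such that, for all $\psi$ and $t$,
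\begin{align*}
S(\psi|\omega_Q)&=S(\psi|\omega_0)+\beta\psi(Q)+\ell,\\
[D\omega_Q:D\omega_0]_t&=e^{-it\ell}e^{-it\beta(\K_0+Q)}e^{it\beta\K_0}.
\end{align*}
\item[(c)] If faithful states $\omega_n$ converge in norm to a faithful state $\omega$, then the Connes cocycles $[D\omega_n:D\omega_0]_t$ converge strongly to $[D\omega:D\omega_0]_t$.
\end{itemize}
\end{lem}
\begin{proof}
For (a) see \cite[Chapter 5]{OP}. The last inequality follows by restricting both states to the abelian algebra generated by $X$, which does not increase the relative entropy, and using the classical Gibbs inequality. Part (b) is Araki's perturbation theory \cite{A}, see also \cite{DJP} and \cite[Chapter 12]{OP}.

For (c), let $\xi_n$, $\xi$ and $\xi_0$ be the vectors in the natural cone of a standard form that represent $\omega_n$, $\omega$ and $\omega_0$, and let $\mathcal{J}$ be the modular conjugation. Then $\|\xi_n-\xi\|^2\leq\|\omega_n-\omega\|$, and the relative modular operators satisfy $\Delta_{\xi_n,\xi_0}^{1/2}A\xi_0=\mathcal{J}A^*\xi_n$. They thus converge on the common core $\NN\xi_0$, and hence in the strong resolvent sense. As the limit is injective, $[D\omega_n:D\omega_0]_t=\Delta_{\xi_n,\xi_0}^{it}\Delta_{\xi_0}^{-it}$ converges strongly.
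\end{proof}

\begin{lem}
\label{Lemma: Packet}
Let $h$ be as in Section \ref{Section: Asymptotic Fields}, and put $D:=1+|t|\lambda^{s-2}$. For $\lambda$ large enough, Eq.~(\ref{Equation-Envelope}) holds with
\begin{align*}
b(x,t):=D^{-3/2}\big(1+D^{-1}|x-t\nabla\varepsilon_1(\kappa)|\big)^{-2}.
\end{align*}
\end{lem}
\begin{proof}
The phase in the definition of $h$ equals $q\cdot(x-t\nabla\varepsilon_1(\kappa))-t\lambda^{s-2}\varphi(q)$, where
\begin{align*}
\varphi(q):=\lambda^{2-s}\big(\varepsilon_1(\kappa+q)-\varepsilon_1(\kappa)-q\cdot\nabla\varepsilon_1(\kappa)\big).
\end{align*}
By Assumption \ref{Assumption}(ii), on a ball containing the support of $\widehat\mu$ all derivatives of $\varphi$ are bounded, and its Hessian is positive definite, uniformly in $\nu$ and large $\lambda$. Stationary phase gives $|h|\leq CD^{-3/2}$. If $|x-t\nabla\varepsilon_1(\kappa)|$ exceeds a large multiple of $D$, integration by parts gives $|h|\leq C|x-t\nabla\varepsilon_1(\kappa)|^{-4}$. Hence $|h|\leq Cb$. The functions $\nabla h$, $\Delta h$ and $w^{-1}\partial_th$ are of the same form, with $\widehat\mu$ multiplied by functions that are bounded together with all their derivatives.

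The map $\nu\mapsto y:=w^{-1}\nabla\varepsilon_1(\lambda\nu)$ is injective on $\{1\leq|\nu|\leq2\}$, and its Jacobian is bounded from below. Therefore
\begin{align*}
\E\,b(x,t)^2\leq CD^{-3}\int_{\R^3}\big(1+D^{-1}|x-twy|\big)^{-4}\,\dd y\leq C(w|t|)^{-3}.
\end{align*}
Together with $b\leq1$ this is the second bound in Eq.~(\ref{Equation-Envelope}).
\end{proof}

\end{document}
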